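# The Kolmogorov dissipation law on the torus with a fixed smooth force

Claude

*Autonomous unpublished manuscript*

This paper concerns the lower bound in the energy dissipation law of the K41 theory. We construct one smooth time-periodic force on the three-dimensional torus, independent of the viscosity, for which this law holds along a sequence of solutions whose Reynolds numbers tend to infinity.

Section 1 states the problem and the result. Section 2 builds a planar model flow, and Section 3 shows that it makes the third velocity component dissipate. Section 4 shows how such a flow can be sustained by a force that does not disturb the flows needed at smaller viscosities. The theorem is proved in Section 5, and two technical lemmas are deferred to Section 6.

## 1. Introduction

### 1.1 The periodic setting

On $\mathbb T^3$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, we consider
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \operatorname{div}u=0,\tag{1.1}$$
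where $u$ and $f$ have zero spatial mean. An overbar denotes the average in space and over long times. The characteristic velocity, the dissipation rate and the Reynolds number are
$$U=\big(\overline{|u|^2}\big)^{1/2},\qquad \varepsilon=\nu\,\overline{|\nabla u|^2},\qquad Re=U\ell_0/\nu ,$$
where $\ell_0$ is the scale of the force. Here $\ell_0=1$. The dissipation law, also called the zeroth law of turbulence, predicts that
$$c_1\,U^3/\ell_0\le\varepsilon\le c_2\,U^3/\ell_0\qquad\text{when }Re\gg1,\tag{1.2}$$
with constants independent of $Re$. Laminar solutions can violate the lower bound. The basic question is whether some fixed smooth force has solutions that satisfy it.

### 1.2 Known results

The upper bound in (1.2) is proved in Doering and Foias [11]. Jarrín [13] studies it for a damped model in $\mathbb R^3$ and records the lower bound as open even in the periodic case. See also [18, Question 1.2].

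Bruè and De Lellis [2] obtained non-vanishing dissipation on a finite time interval with viscosity-dependent forces. Refinements are given in [3, 6, 15, 16]. The closest result to ours is due to Cheskidov [5], who attains (1.2) with time-periodic solutions whose forces $f^\nu$ converge in $C(\mathbb R;L^2)$. In these constructions the force drives the small scales directly, so its regularity, uniformly in $\nu$, is at best Hölder.

### 1.3 The main result

**Theorem 1.1.** *There exist a divergence-free, mean-zero force $f\in C^\infty(\mathbb R\times\mathbb T^3)$, $2\pi$-periodic in time, and viscosities $\nu_j\to0$ with the following property. For each $j$, equation (1.1) with viscosity $\nu_j$ and force $f$ has a smooth, mean-zero, time-periodic solution $u_j$ such that*
$$\|u_j\|_{L^\infty}\le C,\qquad \varepsilon_j\ge c>0,$$
*where $c$ and $C$ do not depend on $j$. Consequently $Re_j\to\infty$ and (1.2) holds.*

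The last sentence follows from $\varepsilon_j=\overline{f\cdot u_j}\le\|f\|_\infty U_j$, which gives $U_j\approx\varepsilon_j\approx1$.

The dissipation is fed by a true cascade. If $P_K$ is the projection on wavenumbers at most $K$, the mean energy flux through $K$ is
$$\overline{f\cdot P_Ku_j}-\nu_j\overline{|\nabla P_Ku_j|^2}=\varepsilon_j+O(K^{-n})+O(\nu_jK^2)\qquad\text{for every }n.$$

As in [2, 14], we use solutions $(v,\theta)$ independent of $x_3$. Then $v$ solves the planar equations and $\theta$ is a passive scalar with a source. The proof has two parts.

**A) Dissipation.** The planar flow is a uniform wind crossed by many small vortex dipoles. It is almost an exact Euler flow, so a very small force sustains it. Dense *stacks* of dipoles give neighbouring particles delays that differ by order one; this is Darwin's drift [10, 20]. Thin *mixers*, which act like Pierrehumbert's random shears [1, 17], then carry $\theta$ to the viscous scale.

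**B) A single force.** For each $\nu_j$ we choose the sustaining force in thin strips. We also require that it drive a second, inviscid flow, which equals the wind outside these strips. The dipoles for smaller viscosities then fit between the strips.

We also borrow three methods: vortex desingularization [4, 19], the comparison of viscous and inviscid transport [7, 9], and the use of an underdetermined system to obtain compactly supported controls [8, 12].

**Notation.** We write $\nabla^\perp=(\partial_2,-\partial_1)$ and
$$L=\lceil\log(1/\nu)\rceil,\qquad N=L^{12},\qquad \kappa=\nu N,\qquad (s,y)=(Nt,Nx).$$
We call $(t,x)$ the slow variables and $(s,y)$ the fast variables. Note that $\kappa^cN^C\to0$ for all $c,C>0$. Constants are absolute, except that the exponent in $N^C$ and the threshold for $\nu$ may depend on everything fixed before $\nu$.

## 2. The model flow

### 2.1 Steady flows on the cylinder

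On $\mathbb R\times\mathbb T$ put $z=y_1+iy_2$ and $G=-\frac1{2\pi}\log|2\sinh(z/2)|$. We look for steady Euler flows
$$w=\nabla^\perp\psi,\qquad \psi=y_1+y_2+G*\omega,\qquad \int\omega=0 .$$
Such a flow tends exponentially to the oblique wind $e=(1,-1)$. We set $a=w-e$. For point vortices of circulations $4\pi\gamma_\alpha$ at $z_\alpha$, the complex force on the vortex $\alpha$ is
$$f_\alpha=\gamma_\alpha\Big(1-i-\sum_{\alpha'\ne\alpha}\gamma_{\alpha'}\coth\frac{z_\alpha-z_{\alpha'}}2\Big).$$

**Lemma 2.1.** *Fix $r>0$. Consider finitely many clusters of at most four vortices, each of total circulation zero and width at most $1$, at horizontal distances at least $1$. Assume $r\le|\gamma_\alpha|\le1$ and $|z_\alpha-z_{\alpha'}|\ge r$. For $\rho$ small, depending only on $r$, there are smooth one-signed $\omega_\alpha$ of mass $4\pi\gamma_\alpha$, supported in $|z-z_\alpha|\le C\rho$. They depend continuously on the data and are bounded in each $C^k$ in terms of $\rho$. With $\omega=\sum\omega_\alpha$:*

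1. *The forces $\mathcal F_\alpha=\frac1{2\pi}\int\omega_\alpha\partial_z\psi$ equal $f_\alpha+O(\rho)$. If they all vanish, $w$ is a steady Euler flow.*
2. *For some $r_1=r_1(r)$, each streamline meeting $|z-z_\alpha|\le r_1$ is a closed curve of non-vanishing curvature or a nondegenerate centre.*

A *dipole* of strength $\gamma$, centre $X$ and separation $\zeta$ has $\gamma_\alpha=\mp\gamma$ at $X\pm\zeta/2$. Our strengths are close to a small fixed $\gamma$, and $\zeta\approx(1+i)\gamma$. At scale $\gamma$, the flow near a dipole is close to that of a translating pair in the plane, whose complex velocity has two simple zeros. Elsewhere $w$ is close to $e$. So the stagnation points other than the centres are nondegenerate saddles in the irrotational region.

The *label* of a streamline is its value of $\psi$ modulo $2\pi$. A streamline coming from $y_1=-\infty$ with a noncritical label crosses to $+\infty$. Its *delay* $T$ is the travel time minus the horizontal distance.

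Near a saddle, $\psi-\psi_c=\xi\eta$ in analytic coordinates. Integrating the power series gives the passage time
$$-\alpha_1(\psi)\log|\psi-\psi_c|+\alpha_2(\psi),\qquad \alpha_1>0,\quad \alpha_1,\alpha_2\text{ analytic}.\tag{2.1}$$
Thus, if a label is at distance $\delta$ from the critical values, each dipole contributes $O(\log(1/\delta))$ to the travel time and $O(\delta^{-C})$ to its first two derivatives.

Some streamline from $-\infty$ does end at a saddle. Otherwise the crossing streamlines would fill an open and closed set, which is impossible because closed streamlines exist. So $T$ is unbounded.

**Proposition 2.2 (the row).** *There is a smooth steady flow with one dipole, centred at $0$, with the following property. On each line parallel to $e$, the functions $1,a_1,a_2,\partial_1a_1,\partial_1a_2$ are linearly independent on the segment $2<y_1<3$.*

**Proof.** The two forces always sum to zero. For point vortices they vanish at a simple root of $\gamma\coth(\zeta/2)=1-i$. Lemma 2.1 and Brouwer's theorem give a smooth solution nearby.

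For $y_1>1$ we have $\mathsf a:=a_1-ia_2=\sum_{n\ge1}c_ne^{-nz}$. The coefficient $c_n$ is close to a nonzero multiple of $\sinh(n\zeta/2)$ for $n=1,2$, so $c_1c_2\ne0$. A relation $b_0+\operatorname{Re}(b_1\mathsf a+b_2\mathsf a')=0$ on the segment extends to the half-line. The exponents $-n(1\pm i)$ are distinct, so $b_0=0$ and $(b_1-nb_2)c_n=0$ for all $n$. Hence $b_1=b_2=0$. ∎

We also need arbitrarily long equilibria with bounded spacing.

**Proposition 2.3 (the stack).** *For every $M\ge1$ there is a smooth steady flow made of $M$ clusters of two dipoles, called rungs. Their spacing and the $C^k$ norms of the flow are bounded independently of $M$. Moreover:*

1. *On a fixed interval of labels all streamlines cross, and $T'$ has a fixed sign, with $cM\le|T'|\le CM$.*
2. *Let $\eta>0$. There is a finite union $O$ of open vertical strips, of total width at most $\eta$ per rung, such that every trajectory starting between the first and last rungs enters the set*
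$$O^*=\{y\in O:\ \text{a segment in }O\text{ parallel to }e\text{ joins }y\text{ to a point where }a\wedge(e\cdot\nabla a)\neq0\}.$$
*The entry times, the widths and the other bounds implicit here depend on $\eta$, but not on $M$ or on the rung.*

**Proof.** *One rung.* A rung with parameter $\sigma$ has dipoles of strengths $\gamma(1\pm\sigma)$, centres $X$ and $X+i\pi+\xi$, and separations $\gamma\hat\zeta$ and $\gamma\hat\zeta'$. Its *internal equations* say that the two forces in each dipole are equal, and that the total force on the first dipole vanishes. After normalization they converge, as $\gamma\to0$, to
$$1-i=\frac{2(1+\sigma)}{\hat\zeta}=\frac{2(1-\sigma)}{\hat\zeta'},\qquad \hat\zeta\hat\zeta'\tanh''(\xi/2)=0 .$$
So for small $\gamma$ they have a nondegenerate solution $q(\sigma)=(\hat\zeta,\hat\zeta',0)$, where $\xi=0$ by symmetry. The moments $m_n^\pm=\sum\gamma_\alpha e^{\pm n(z_\alpha-X)}$ of this solution satisfy
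$$m_n^-=-m_n^+,\qquad m_1^+=\dot m\sigma+O(\sigma^2),\qquad m_2^+=m+O(\sigma).$$
Both $\dot m$ and $m$ are asymptotic to $-4(1+i)\gamma^2$. We now fix $\gamma$.

*The chain.* For small $\sigma$, define $d_*$ by $e^{-d_*}=-(\dot m\sigma/m)^2$. Give rung $l$ the parameter $\sigma e^{t_l}$ and the internal variables $q(\sigma e^{t_l})+q_l$, and put
$$X_{l+1}-X_l=d_l=d_*-t_l-t_{l+1}+\delta_l .$$
Here $t_l$ is real, and $t_l=0$ unless $l$ is even and $l<M$. We restrict to $|q_l|\le\sigma^2$, $|\delta_l|\le\sigma^{1/2}$, $|t_l|\le\sigma^{1/4}$, and apply Lemma 2.1 with $\rho\le\sigma^6$.

Expanding the hyperbolic cotangent, the force on a rung from one at offset $d$ to its right is $2\sum_n m_n^+\tilde m_n^-e^{-nd}$, where $\tilde m_n^-$ refers to the second rung. Hence the internal equations take the form $q_l=O(\sigma^3)$. The total force on the first $l$ rungs is
$$2m^2e^{-2d_l}\big(e^{\delta_l}-1+O(\sigma)\big),$$
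so its vanishing takes the form $\delta_l=O(\sigma)$. The total force on all the rungs vanishes identically.

We also align the labels. The potential of rung $l$ tends to constants $\pm I_l$ as $y_1\to\pm\infty$. Put
$$\lambda_l=\operatorname{Re}X_l+\operatorname{Im}X_l+\sum_{n<l}I_n-\sum_{n>l}I_n .$$
Then $\lambda_{l+1}-\lambda_l=\lambda_*-t_l-t_{l+1}+O(\sigma^{1/2})$, where $\lambda_*=\operatorname{Re}d_*+\operatorname{Im}d_*+\text{const}$. Choose $\sigma$ small with $\lambda_*\in2\pi\mathbb Z$. For even $l<M$, add the equation $\lambda_{l+1}-\lambda_{l-1}=2\lambda_*$. It takes the form $t_l=O(\sigma^{1/2})$.

All error terms are continuous and uniform in $M$. Brouwer's theorem gives a solution, and all the forces then vanish.

*Point 1.* Near rung $l$ and away from its vortices, $\psi-\lambda_l$ differs by $O(\sigma)$ from the stream function of the isolated point-vortex rung with $\sigma=0$. The delay of that rung is unbounded, so its derivative is bounded away from zero on some compact interval of crossing labels. The spacing is $O(|\log\sigma|)$, and $\lambda_l-\lambda_1=O(\sigma^{1/4})$ modulo $2\pi$. Measuring labels from $\lambda_1$ and summing over the rungs gives point 1.

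*Point 2.* Start with an open dense set of abscissas, of measure at most $\eta$ per rung, that contains those of the stagnation points.

A closed streamline as in Lemma 2.1(2), or a centre, has a point where $w=\lambda e$ with $\lambda\le0$. There $a\wedge(e\cdot\nabla a)$ is a nonzero multiple of $(e\cdot\nabla)^2\psi\ne0$. So these trajectories meet $O^*$.

For the isolated point-vortex rung, $a_1-ia_2$ behaves like $ce^{-2z}$ at $+\infty$, with $c\ne0$, and therefore rotates along lines parallel to $e$. Hence $a\wedge(e\cdot\nabla a)$ vanishes identically on no segment of such a line. By closeness and analyticity, the same holds for the stack within distance $2$ of a rung and outside the discs of radius $r_1$. Every remaining trajectory meets $O$ in that region.

The set $O^*$ is open, and the restrictions of the stacks to windows of a few rungs form a precompact family in $C^\infty$. Compactness gives finitely many strips and uniform bounds. ∎

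### 2.2 The mixers

A Galilean change turns a row or a stack into $w(y_1-Y,\,y_2-s-\varphi)+e_2$. This flow slides vertically and tends to $e_1$. We call it a piece of type $+$, with phase $\varphi$. Its mirror image in $y_2$ has type $-$.

We cut off each piece between distances $L$ and $L+1$ from its vortices, replacing $G*\omega$ by its limiting constants. The flow is still steady in the sliding frame. The error in the Euler equation, and the change in $T'$, are $O(e^{-L})$ in every $C^k$.

A *section* is a set $\{y_1=\text{const}\}$, with coordinates $(s,y_2)\in(\mathbb R/2\pi N\mathbb Z)^2$. Its frequencies are $k=(k_0,k_2)\in N^{-1}\mathbb Z^2$. Up to translations, the transit map across a piece of type $\pm$ is the shear
$$(s,y_2)\mapsto(s,y_2)+T\cdot(1,\pm1),$$
where $T$ is a function of $y_2\mp s$. Consecutive pieces of one type can be *aligned*, by choosing their phases, so that their delays add.

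A *group* is a sequence of aligned rows of one type. A *block* is a sequence of groups of alternating types. Consecutive rows are separated by slabs of width $20$ in which the flow is $e_1$.

**Lemma 2.4.** *There are $M_0$ and $C_0$ with the following property. Take either*
$$\xi_0=1,\quad \mathcal K=\mathbb Z^2\setminus\{0\},\qquad\text{or}\qquad \xi_0=L^{-3},\quad \mathcal K=\{k:\operatorname{dist}(k,\mathbb Z^2)\ge\xi_0\}.$$
*Then the phases of a block of $C_0L$ groups of $M_0/\xi_0$ rows can be chosen so that $\|\Pi \mathsf U\Pi\|_{L^2\to L^2}\le\frac12$. Here $\mathsf U$ is composition with the transit map, and $\Pi$ projects on $\{k\in\mathcal K:|k|\le2\kappa^{-1/2}\}$.*

We call these blocks *short* and *long*. A *mixer* consists of $C_1L^3$ short blocks, a long block and one more short block, with $C_1$ large. Its length is $O(L^5)$.

### 2.3 The flow of generation $j$

For a stream function $\psi$, write
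$$D_\psi=\partial_s+\nabla^\perp\psi\cdot\nabla,\qquad D=\partial_s+\partial_1,\qquad \mathcal E(\psi)=D_\psi\Delta\psi,\qquad\mathcal E_\kappa(\psi)=\mathcal E(\psi)-\kappa\Delta^2\psi .$$
The last two are the Euler and Navier–Stokes operators in vorticity form. We identify a set of abscissas with the strips above it.

A periodic function $B$ supported in $\Sigma$ is *passive* if $D_{y_2+B}$ is the image of $D$ under a diffeomorphism that preserves time and area and is the identity outside $\Sigma$. Outside $\Sigma$, its trajectories are then exactly those of the wind $e_1$.

A set $\Sigma_i$ of slow abscissas is *admissible* if it is a finite union of closed intervals, is invariant under the shift by $\pi$, has length at most $2^{-i-2}$, and lies modulo $\pi$ in
$$(\tfrac32,\tfrac52)\cup\{|x_1+2^{-i}|\le2^{-i-3}\}.$$

Suppose disjoint admissible sets $\Sigma_i$, $i<j$, are given, with union $\Sigma_{<j}$. Put a mixer at $x_1=-2^{-j}$. Fill each component of $(\frac32,\frac52)\setminus\Sigma_{<j}$ with a stack of type $+$, leaving fast margins of about $2L$, and align these stacks. On the other half of the circle, put the image of this configuration under $(x_1,x_2)\mapsto(x_1+\pi,-x_2)$.

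The result has stream function $y_2+A$. The mirror symmetry makes $A$ periodic, and
$$\mathcal E(y_2+A)=O(\kappa)\quad\text{in every }C^k .\tag{2.2}$$

The stretch between two mixers is a *stack region*. It has at least $cN$ rungs, so its total delay satisfies $cN\le|T'|\le CN$ on a fixed interval. Its transit map $\Phi_\pm$ is unchanged if a passive function supported in $\Sigma_{<j}$ is added. The coefficient of $e^{ik\cdot}$ in $e^{ik\cdot}\circ\Phi_\pm^{-1}$ therefore satisfies
$$|\mathsf m_\pm(k)|=\Big|\frac1{2\pi}\int e^{i(k_0\pm k_2)T}\Big|\le1-c\qquad\text{if }k_0\pm k_2\ne0 .\tag{2.3}$$

## 3. Dissipation in the third component

Fix $\chi\in C_c^\infty(\frac14,\frac34)$ with $\int\chi=1$, and let $h=\chi(x_1)\cos x_2$.

**Proposition 3.1.** *Let $B$ be passive and supported in $\Sigma_{<j}$, with $|\nabla B|\le\frac12$ and with derivatives bounded independently of $\nu$ in the slow variables. Let $v$ be smooth, periodic and divergence-free, with*
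$$|v-\nabla^\perp(y_2+A+B)|\le\kappa N^C .$$
*For small $\nu$, the time-periodic mean-zero solution of $\partial_t\theta+v\cdot\nabla\theta-\nu\Delta\theta=h$ satisfies $\|\theta\|_\infty\le C$ and $\nu\overline{|\nabla\theta|^2}\ge c$.*

We unroll the variable $y_1$ and put $\mathcal A=\partial_s+v\cdot\nabla-\kappa\Delta$. On a section, $\langle\cdot\rangle$ is the average and $\|\cdot\|$ the normalized $L^2$ norm. A section is *free* if it is at distance at least $3$ from the supports of $\nabla A$ and $B$.

We use the backward diffusion $dY=-v\,d\tau+\sqrt{2\kappa}\,dW$, $dS=-d\tau$. Given two free sections, $Pg$ is the expected value of $g$ where a path started on the downstream section first meets the upstream one. Bounded solutions of $\mathcal Au=0$ satisfy $u_{\rm down}=Pu_{\rm up}$. Near a free section, a path moves a unit distance against its drift with probability at most $e^{-c/\kappa}$. We absorb such events into the error terms.

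### A) Energy flux

Let $\mathcal Au=0$ and $|u|\le1$. For $|m|\le1$ set
$$J_m=\langle v_1(u-m)^2-\kappa\partial_1(u-m)^2\rangle,\qquad \mathcal D[a,b]=\kappa\int_a^b\langle|\nabla u|^2\rangle\,dy_1 .$$
Then $J_m(a)-J_m(b)=2\mathcal D[a,b]$. So one value of $m$ minimizes $J_m$ on all sections, and we write $V$ for the minimum. On a free section,
$$\tfrac12\|u-m\|^2-\kappa^{20}\le J_m\le3\|u-m\|^2+\kappa^2\|\partial_1u\|^2 .\tag{3.1}$$
For the lower bound, note that $n=\|u-m\|^2$ obeys $\kappa n'\ge n/2-J_m$ and that $J_m$ decreases. A failure would make $n$ exponentially large one unit downstream.

The same argument for the conserved flux $\langle v_1u-\kappa\partial_1u\rangle$ gives
$$\langle Pg\rangle=(1+O(\kappa^{1/2}))\langle g\rangle+O(\kappa^{20}\sup g)\qquad\text{for }g\ge0.\tag{3.2}$$

**Lemma 3.2.** *Let $a_0<a_1<\dots$ be sections in the middle of free slabs, and let $1\le\Lambda\le N$. Suppose that*
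$$V(a_{l+1})\le\Lambda\,\mathcal D[a_l,a_{l+1}]+\kappa^5\qquad\text{for }l\le C\Lambda L .\tag{3.3}$$
*Then $\operatorname{osc}u\le\kappa$ downstream of the slab containing the last section.*

**Proof.** We get $V(a_{l+1})\le(1-c/\Lambda)V(a_l)+\kappa^5$. Averaging $J_m$ over a unit slab gives $V(a_1)\le C$. Hence $V\le\kappa^4$ at the last section.

Use (3.1) and the local boundedness estimate on parabolic cylinders of radius $\sqrt\kappa$ that follow the wind. This gives $|u-m|\le N^C\kappa^{-1/2}\kappa^2$ on a section. The maximum principle concludes. ∎

### B) Crossing the mixers and the stacks

**Lemma 3.3.** *Consider a row or a stack region, with transit map $\Phi$. Outside a set of starting points of measure $\kappa^c$, the following holds with probability at least $1-\kappa^c$. The diffusion arrives within $\kappa^c$ of the point given by $\Phi^{-1}$, and in the case of a row it takes time $O(L)$.*

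**Proof.** Discard the labels within $\delta=\kappa^{c_0}$ of the $O(N)$ critical values. For the flow $\nabla^\perp(y_2+A+B)$, consider the entrance point of the trajectory through $(s,y)$ and the travel time from that point. By (2.1), their derivatives of order at most two are bounded by $N^C\delta^{-C}$, with an absolute power of $\delta$. The first is constant along trajectories and the second changes at unit rate.

By Itô's formula and Doob's inequality, their deviations along the diffusion have size $\kappa^{1/2}N^C\delta^{-C}$ up to time $CNL$. Take $c_0$ small. ∎

**Lemma 3.4.** *Inequality (3.3) holds in two cases.*

1. *With $\Lambda=CL^2$, for sections separating consecutive short blocks, if $v$ is the model flow and $u$ is $2\pi$-periodic in $s$ and $y_2$.*
2. *With $\Lambda=CL^5$, for sections two laps apart, with no further assumption.*

**Proof.** Write $\mathcal D=\mathcal D[a_l,a_{l+1}]$ and subtract from $u$ the minimizing constant.

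In a mixer let $w$ be the model flow, and put $g=(\partial_s+w\cdot\nabla)u=\kappa\Delta u+(w-v)\cdot\nabla u$. Test this equation with $\kappa\operatorname{div}(\vartheta^2\nabla u)$, where $\vartheta(y_1)$ is a cutoff. Since $\nabla w$ is bounded, we obtain $\int\langle g^2\rangle dy_1\le C\mathcal D$ over the mixer, or over the block in case 1.

In a free slab, $\partial_su=g-\partial_1u$. So next to each block we can choose a section on which $\kappa\|\nabla_{s,y}u\|^2\le C\mathcal D$. On these sections, the frequencies $|k|>\kappa^{-1/2}$ contribute at most $C\mathcal D$ to $\|u\|^2$.

By (2.1), the transit time between two such sections is at most $C\Lambda$ outside a set of measure $\kappa^{20}$. Integrating $g$ along trajectories gives
$$\|\mathsf Uu_{\rm out}-u_{\rm in}\|\le C\mathsf e,\qquad \mathsf e=(\Lambda\mathcal D+\kappa^{10})^{1/2}.$$

The operator $\mathsf U$ is unitary. It preserves the constants and each *sector*, that is, each class of frequencies modulo $\mathbb Z^2$. So for a block, the $\mathcal K$-parts of $u_{\rm in}$ and $u_{\rm out}$ have the same norm up to $O(\mathsf e)$. By Lemma 2.4, the first is at most half the second, up to $O(\mathsf e)$. Both are therefore $O(\mathsf e)$. With (3.1), this proves case 1.

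In case 2, the long block shows that the sectors at distance at least $L^{-3}$ from $\mathbb Z^2$ carry norm $O(\mathsf e)$ throughout the mixer.

In a sector $\xi+\mathbb Z^2$ with $|\xi|<L^{-3}$, divide by $e^{i\xi\cdot}$. A short block then acts as it does for $\xi=0$, multiplied by a phase. This phase is $1+O(L^2|\xi|)$ outside a set of measure $\kappa^{20}$, which is negligible for frequencies below $2\kappa^{-1/2}$. The previous argument then bounds all modes of the sector except $\xi$ itself.

Let $\Pi_0$ project on $|k|<L^{-3}$. At both ends of each mixer we have shown
$$\|(1-\Pi_0)u\|\le C\mathsf e',\qquad \mathsf e'=\mathsf e+L^{-1}V(a_l)_+^{1/2}.$$

Let $u^0=\Pi_0u$ at the entrance of a stack region. By (3.2) and Lemma 3.3, at its exit $u=u^0\circ\Phi_\pm^{-1}+O(\mathsf e')$ in $L^2$. The map $\Phi_\pm$ preserves sectors, and $\Pi_0$ keeps at most one frequency in each. Hence
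$$\sum_k\big(1-|\mathsf m_\pm(k)|^2\big)|\widehat{u^0}(k)|^2=\|(1-\Pi_0)(u^0\circ\Phi_\pm^{-1})\|^2\le C\mathsf e'^2 .$$

The norms of the sectors are preserved across mixers and stack regions, up to $O(\mathsf e')$ in $\ell^2$. Every $k\ne0$ has $k_0+k_2\ne0$ or $k_0-k_2\ne0$. Using both stack regions and (2.3), we find that the variance of $u$ is $O(\mathsf e'^2)$.

By (3.1), $V(a_{l+1})\le C\mathsf e'^2$. Since $V(a_l)=V(a_{l+1})+2\mathcal D$, the term with $L^{-2}$ can be absorbed. ∎

**Lemma 3.5.** *Start the diffusion at any point just downstream of a mixer. Its arrival point just upstream, modulo $2\pi\mathbb Z^2$, is uniformly distributed up to $\kappa^c$ in total variation.*

**Proof.** For the model flow, this follows from Lemmas 3.2 and 3.4(1) and from (3.2).

To compare with $v$, we bound the duration of the crossing. For a single row, the expected time $\tau$ to reach a section just upstream solves $\mathcal A\tau=1$. Integration over sections gives $\langle\tau\rangle\le CL$ just downstream. In the sliding frame $\tau$ is independent of time, so the local boundedness estimate loses only a factor $\kappa^{-1/2}$. Thus $\tau\le CL\kappa^{-1/2}$ there.

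The mixer is therefore crossed before time $\kappa^{-2/3}$, except with probability $\kappa^c$. Up to that time, Girsanov's formula bounds the relative entropy of the two path laws by $\kappa^{-5/3}(\kappa N^C)^2$. Pinsker's inequality concludes. ∎

### C) Proof of Proposition 3.1

Let $X_0,X_1,\dots$ be the successive arrival points on the sections $x_1\in\pi\mathbb Z$, and let $E_n$ be the value of $e^{ix_2}$ at $X_n$.

By Lemma 3.5 and (3.2), on each free section beyond the first mixer, the law of the path is at most $2N^2$ times the uniform law, up to mass $\kappa^c$. So Lemma 3.3 applies to every later row and stack region.

Outside an event of probability $\kappa^c$, the mixer met after $X_n$ displaces the path by $O(L^5)$. The stack region then multiplies $e^{ix_2}$ by a phase that depends only on the label. Given $X_n$, that label is almost uniform by Lemma 3.5. Therefore, for $n\ge1$,
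$$\mathbb EE_{n+1}=\mathsf m_\pm(0,1/N)\,\mathbb EE_n+O(L^5/N).$$
This also holds for $n=0$ if the error is averaged over the starting point.

Now let $P$ correspond to one lap from the section $x_1=0$, and let $\mathsf m=\mathsf m_+(0,1/N)\,\mathsf m_-(0,1/N)$. Then $|\mathsf m|\le1-c$ and
$$\|P^ne^{ix_2}\|_\infty\le C(1-c)^n+CL^5/N,\qquad \|P^ne^{ix_2}-\mathsf m^ne^{ix_2}\|_{L^1}\le CL^5/N .$$

In the strip $0<x_1<1$ the flow is $e_1+O(\kappa N^C)$. So on the section $x_1=0$ we have $\theta=P(\theta+\cos x_2)+O(\kappa^c)$. Iterating $n_0=CL^6$ times gives
$$\theta=\sum_{n=1}^{n_0}P^n\cos x_2+P^{n_0}\theta+o(1).$$
By Lemmas 3.2 and 3.4(2), $\operatorname{osc}P^{n_0}\theta\le\kappa\operatorname{osc}\theta$. Since $n_0L^5/N\to0$, the oscillation of $\theta$ on the section is bounded.

From any other point, including those on closed streamlines, the source contributes $O(1)$ before the path reaches this section. As $\theta$ has mean zero, $\|\theta\|_\infty\le C$.

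The same identity gives $\langle\theta\cos x_2\rangle=\frac12\operatorname{Re}\frac{\mathsf m}{1-\mathsf m}+o(1)$ at $x_1=0$. Testing the equation with $\cos x_2$ shows that this quantity increases by $\frac12\int_0^{x_1}\chi+o(1)$ across the strip. Hence
$$\nu\overline{|\nabla\theta|^2}=\overline{h\theta}=\frac1{8\pi}\,\frac{1-|\mathsf m|^2}{|1-\mathsf m|^2}+o(1)\ge c .\qquad∎$$

## 4. One force for two flows

For a periodic function $\beta$, let $\Xi^r$ be the flow of $\nabla^\perp\beta$ at frozen time. Define
$$\beta\star\Psi=\Psi+\int_0^1(D_\Psi\beta)\circ\Xi^{-r}\,dr .$$
Since $[D_\Psi,\nabla^\perp\beta\cdot\nabla]=\nabla^\perp(D_\Psi\beta)\cdot\nabla$, the field $D_{\beta\star\Psi}$ is the image of $D_\Psi$ under $\Xi^1$. So this operation produces passive functions. Its derivative at $\beta=0$ is $D_\Psi$.

**Proposition 4.1.** *There are absolute constants $c_*,C_*$ with the following property. Let $B=\sum_{i<j}b_i$ range over a compact subset of $C^\infty$ in the slow variables. Assume that each $b_i$ is passive, is supported in $\Sigma_i$, and satisfies $\|b_i\|_{C^3}\le c_*2^{-C_*i}$.*

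*For small $\nu$ there is an admissible $\Sigma_j$, disjoint from $\Sigma_{<j}$, such that the equation*
$$\mathcal E_\kappa(y_2+A+B+\phi)=\mathcal E\big(\beta''\star(\beta'\star(y_2+B))\big)+F\tag{4.1}$$
*has a periodic solution for every such $B$ and every $F$ of zero spatial mean with $\|F\|_{L^2}\le\kappa^{j+50}$. The functions $\beta',\beta''$ are supported in $\Sigma_j$, and*
$$\|\nabla\phi\|_\infty+\|\beta'\|_{C^{j+10}}+\|\beta''\|_{C^{j+10}}\le\kappa N^C .$$
*They stay in a bounded subset of $C^\infty$ and depend continuously on $(B,F)$.*

### 4.1 The inviscid linear problem

Put $\Psi=y_2+B$ and $\psi=\Psi+A$. The linearized Euler operator is $\mathcal E'_\psi\phi=D_\psi\Delta\phi+\nabla^\perp\phi\cdot\nabla\Delta\psi$. For $\beta$ supported away from $\Sigma_{<j}$, the inviscid linearization of (4.1) is
$$\mathcal L(\phi,\beta)=\mathcal E'_\psi\phi-D^2\Delta\beta .$$

We use the spaces $H^{m,n}=L^2_tH^{m+n}_x\cap H^m_tH^n_x$, with $m\ge0$ and $n\in\mathbb Z$. They are invariant under Galilean changes. Passing between slow and fast variables costs only powers of $N$.

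**Lemma 4.2.** *Fix $m_0$. For small $\nu$ there are an admissible $\Sigma_j$, disjoint from $\Sigma_{<j}$, and a linear map $\mathcal R:F\mapsto(\phi,\beta)$, continuous on smooth functions of zero spatial mean, with $\operatorname{supp}\beta\subset\Sigma_j$. For $(m,n)=(0,2)$, and for $n=1$ with $m\le m_0$, it satisfies*
$$\|\phi\|_{m,n+2}+\sum_{l\le2}\|D^l\beta\|_{m,n+2}\le N^C\|F\|_{m,n}\tag{4.2}$$
*and $\|\mathcal L\mathcal RF-F\|_{m,n}\le\kappa\|F\|_{m,n}$.*

We first solve the problem with $\beta$ spread over the stacks. We then concentrate $\beta$ in thin strips, which creates a rapidly oscillating error, and remove that error with a parametrix.

**Proof. A) A solution with wide support.** Here we use the slow variables.

All orbits of $D_\Psi$ close after one lap. Given $G$ of zero spatial mean, let $Q$ be its integral along the orbits. Between the mixer at $-2^{-j}$ and $x_1=1$, it is a mean-zero function of $\xi=(x_1-t,x_2)$. The function
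$$\zeta_1=\frac1{2\pi}\int_0^{2\pi}\tau\,(G-\chi Q)\circ\exp(\tau D_\Psi)\,d\tau$$
solves $D_\Psi\zeta_1=G-\chi Q$, and $\|\zeta_1\|_{L^2}\le C\|G\|_{L^2}$.

We absorb $\chi Q$ in the strip given by Proposition 2.2, behind one row of that mixer. There are $g_1,g_2$ supported in this strip, equal to $N$ times fixed smooth functions of the fast variables, whose integrals along the lines of $D$ satisfy
$$\int g_k=0,\qquad\int g_k\,a=e_k,\qquad\int g_k\nabla a=0 .$$
Let $D^{-1}$ denote integration from upstream. Set
$$H=\nabla\Delta^{-2}Q,\qquad \beta_0=\sum_k(D^{-1}g_k)H_k,\qquad b_0=D\beta_0=\sum_k g_kH_k .$$
Since $a$ is harmonic in the strip,
$$(\mathcal E'_\psi-\mathcal E'_\Psi)b_0=a\cdot\nabla\Delta b_0=\Delta\operatorname{div}(ab_0)-2\,\partial_l\partial_{l'}(\partial_la_{l'}\,b_0).$$
Its integral along the lines of $D$ is $\Delta\operatorname{div}H=Q$. So $\zeta_2=D^{-1}(\chi Q-a\cdot\nabla\Delta b_0)$ is supported between the strip and $x_1=1$.

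The operator $D^{-1}$ commutes with derivatives, and $H$ is constant along its lines. Thus $\zeta_2$ is a sum of three kinds of terms:

- a bounded multiple of $Q$;
- third derivatives of bounded multiples of $H$;
- second derivatives of $O(N)$ multiples of $H$, supported in a strip of width $1/N$.

Hence $\|\zeta_2\|_{L^2_tH^{-4}_x}\le C\|G\|_{L^2}$ with an absolute constant.

The spatial mean of $\zeta_1+\zeta_2$ is constant in time. Subtract it and let $\Theta=\Delta^{-1}(\zeta_1+\zeta_2)$. Then
$$\mathcal E'_\Psi\Theta+a\cdot\nabla\Delta b_0=G+\mathcal K_0G,\qquad\mathcal K_0G=\nabla^\perp\Theta\cdot\nabla\Delta B .$$
The support of $\zeta_2$ is at distance at least $2^{-i-2}$ from $\Sigma_i$. Interior elliptic estimates give
$$\|\mathcal K_0\|_{L^2\to L^2}\le C\sum_i2^{Ci}\|b_i\|_{C^3}\le\tfrac12 ,$$
and this fixes $c_*$ and $C_*$.

For $m,n\ge0$ the map $G\mapsto\Theta$ sends $H^{m,n}$ to $H^{m,n+2}$. By the transport equation for $\Delta\Theta$, the operator $\mathcal K_0$ gains one derivative in both space and time. So $I+\mathcal K_0$ is invertible on each $H^{m,n}$, with bound $N^C$. We take $G=(I+\mathcal K_0)^{-1}F$.

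Around each stack and each mixer, take a cutoff $\vartheta(x_1)$ equal to $1$ near the support of $\nabla A$. Put $\beta_1=-\vartheta D^{-1}(\tilde\vartheta\Theta)$ there, where $\tilde\vartheta$ is a slightly wider cutoff. Then $\Theta+D\beta_1$ vanishes near the support of $\nabla A$. It follows that
$$\phi=\Theta+D\beta_1+b_0,\qquad\beta=\beta_1+\beta_0$$
solve $\mathcal L(\phi,\beta)=F$. They satisfy (4.2). For $D^2\beta_1$, this uses that $\Delta D\Theta=F-a\cdot\nabla\Delta b_0$ away from $\Sigma_{<j}$.

**B) Concentration in thin strips.** Let $\mu_0$ be smooth and $1$-periodic, with mean one, and supported in a fraction $\eta$ of each period. Let
$$\mu=1+\vartheta_1\big(\mu_0(y_1/\ell)-1\big).$$
The cutoff $\vartheta_1$ vanishes outside the stacks and within a large fixed number of rungs from their ends. It equals $1$ in the rest of each stack, after a transition of unit length.

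Replacing $\beta_1$ by $\mu\beta_1$ gives $\mathcal L(\phi,\beta)=F-E$, where $E=D^2\Delta((\mu-1)\beta_1)$. Multiplication by $\mu-1$ maps $H^1_x$ to $H_x^{-1}$ with norm $O(\ell)$, up to powers of $N$. Its first two derivatives do the same from $H^3_x$ to $H_x^{-3}$. Therefore
$$\|E\|_{m,-m-5}\le N^C\ell\,\|F\|_{m,1},\qquad \|E\|_{m,n}\le(N/\ell)^C\|F\|_{m,n}.\tag{4.3}$$

**C) A parametrix in the stacks.** Work in the sliding frame, where $D=\partial_s+e\cdot\nabla$ and $D_\psi=D+a\cdot\nabla$. Take $O$ from Proposition 2.3.

We claim that any $E$ supported inside a stack, away from its ends, can be written as
$$E=\mathcal L(\phi,\beta)+RE,\qquad \operatorname{supp}\beta\subset O .$$
Here $(\phi,\beta)$ obeys (4.2) with $E$ in place of $F$, for all $m\ge0$ and $n\in\mathbb Z$. The operator $R$ maps $H^{m,n}$ to $H^{m,n+1}$ with norm $N^C$, and it enlarges supports by a bounded amount.

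By a partition of unity, assume that $E$ is supported in a small disc which the flow carries into $O^*$ at time $\tau_0$. Let $\vartheta(\tau)$ drop from $1$ to $0$ near $\tau_0$, and put
$$\zeta'=\int_0^\infty\vartheta(\tau)\,E\circ\exp(-\tau D_\psi)\,d\tau .$$
Then $E'=E-D_\psi\zeta'$ is supported in a small disc of $O^*$.

A function supported in a strip equals $D^2Z$, with $Z$ supported in the same strip, exactly when its moments against $1$ and $y_1$ along the lines of $D$ vanish. These moments are functions of $\xi=y-se$, and taking them maps $H^{m,n}$ to $H^{m+n}$.

By the definition of $O^*$, the strip contains three points, on the line through the disc parallel to $e$, at which the values $a^k$ of $a$ are pairwise independent. Let $\tau_k$ be their abscissas. Take $\zeta''=\sum_k\varrho_k(y_1)H_k(\xi)$, with narrow bump functions $\varrho_k$ at $\tau_k$. The two moments of $D_\psi\zeta''$ are obtained from $H$ by a first-order differential operator. Its principal symbol at the covector $\varpi$ is close to
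$$H\mapsto i\sum_{k=1}^3(a^k\cdot\varpi)\,H_k\,(1,\tau_k).$$
For $\varpi\ne0$, at least two of the numbers $a^k\cdot\varpi$ are nonzero. So this symbol is onto $\mathbb C^2$.

A properly supported right parametrix gives $H\in H^{m+n+1}$ for which the moments of $D_\psi\zeta''-E'$ lie in $H^{m+n+1}$. Subtract bump functions times these moments. With $\zeta=\zeta'+\zeta''$, we obtain
$$D_\psi\zeta-D^2Z=E+E'',\qquad E''\in H^{m,n+1},$$
where $\zeta,Z,DZ,D^2Z\in H^{m,n}$.

Let $\mathcal N$ be convolution with a Newton kernel truncated to a tiny disc. Then $\Delta\mathcal N=I+S$, where $S$ is smoothing in space and commutes with $D$. For $(\phi,\beta)=(\mathcal N\zeta,\mathcal NZ)$,
$$\mathcal L(\phi,\beta)-E=E''+S(E+E'')+[a\cdot\nabla,S]\zeta+\nabla^\perp\mathcal N\zeta\cdot\nabla\Delta\psi .$$
Each term lies in $H^{m,n+1}$. This proves the claim.

**Conclusion.** Apply the parametrix $m_0+7$ times to the error of part B. By (4.3), the final remainder has norm at most $N^C\ell$ in each of the required spaces, with $C$ independent of $\ell$.

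Choose $\ell$ to be a negative power of $N$ that makes this norm at most $\frac12$. Summing $CL$ terms of the Neumann series gives $\mathcal R$.

The support of $\beta$ lies in the mixers, in the margins of the stacks, in $O$, and in the strips of $\mu_0$. For small $\eta$ and $\nu$, these fit in an admissible set $\Sigma_j$ that is independent of $B$. ∎

### 4.2 The viscous problem

**Proof of Proposition 4.1. A) An approximate solution.** Let
$$\mathcal G(\phi,\beta)=\mathcal E_\kappa(\psi+\phi)-\mathcal E(\beta\star\Psi).$$
The supports of $\nabla A$ and $B$ are disjoint. So (2.2) gives $\mathcal G(0)=O(\kappa N^C)$ in every $C^k$.

At points of size $\kappa N^C$, the derivative of $\mathcal G$ differs from $\mathcal L$ by $O(\kappa N^C)$, with a fixed loss of derivatives. Each step of the iteration $X\mapsto X-\mathcal R\mathcal G(X)$ therefore gains a factor $\kappa N^C$ and loses a fixed number of derivatives.

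Take $m_0$ large in terms of $j$. After $j+51$ steps we have a smooth pair $(\phi',\beta')$, of size $\kappa N^C$ in $C^{j+20}$, with $\|\mathcal G(\phi',\beta')\|_{L^2}\le\kappa^{j+50}$. Put $\psi_*=\psi+\phi'$ and $\Psi_*=\beta'\star\Psi$.

**B) A right inverse.** The linearization at this point is
$$\mathcal L_*(\phi,\beta)=\mathcal E'_{\psi_*}\phi-\kappa\Delta^2\phi-\mathcal E'_{\Psi_*}D_{\Psi_*}\beta .$$
The difference $\mathcal L_*-\mathcal L$ has coefficients $O(\kappa N^C)$. It involves at most four spatial derivatives of $\phi$, $\beta$ and $D\beta$. So (4.2) gives
$$\|\mathcal L_*\mathcal RG-G\|_{L^2}\le\kappa N^C\|G\|_{0,2}.\tag{4.4}$$

Split $G\in L^2$, of zero spatial mean, according to its spatial frequency $k$ and time frequency $\lambda$.

- For $|k|\le\kappa^{-1/3}$ and $|\lambda|\le\kappa^{-1}$, apply $\mathcal R$ and use (4.4).
- For $|k|\le\kappa^{-1/3}$ and $|\lambda|>\kappa^{-1}$, take $\phi=\partial_s^{-1}\Delta^{-1}G$ and $\beta=0$.
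- For $|k|>\kappa^{-1/3}$, take $\phi=\Delta^{-1}\zeta$, where $\zeta$ is the periodic mean-zero solution of $(D_{\psi_*}-\kappa\Delta)\zeta=G$.

In the third case, the energy estimate gives $\|\nabla\zeta\|_{L^2}\le\kappa^{-2/3}\|G\|_{L^2}$. The remainder $G_1=\nabla^\perp\phi\cdot\nabla\Delta\psi_*$ has norm at most $\kappa^{-2/3}N^C\|G\|_{L^2}$, both in $H^{0,2}$ and in space-time $H^1$. Truncate $G_1$ at frequency $\kappa^{-1}$, and cancel the truncation using $\mathcal R$ and (4.4).

In all three cases the final error is at most $\kappa^{1/3}N^C\|G\|_{L^2}$. A Neumann series gives an exact right inverse $\mathcal R_*$ of $\mathcal L_*$. It satisfies
$$\|\phi\|_{0,4}+\|\partial_s\phi\|_{0,2}\le\kappa^{-5}\|G\|_{L^2},\qquad\|\beta\|_{C^k}\le\kappa^{-k-4}\|G\|_{L^2}\quad(k\le j+10).$$
The map $\mathcal R$ has only been applied to functions with frequencies $O(1/\kappa)$. So $G\mapsto\beta$ is bounded from $L^2$ into every $C^k$.

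**C) The exact solution.** Seek $(\phi-\phi',\beta'')=\mathcal R_*G$. Equation (4.1) becomes
$$G+\mathcal Q(G)=F-\mathcal G(\phi',\beta'),$$
where $\mathcal Q(0)=0$ and
$$\|\mathcal Q(G)-\mathcal Q(\tilde G)\|_{L^2}\le\kappa^{-30}\big(\|G\|_{L^2}+\|\tilde G\|_{L^2}\big)\|G-\tilde G\|_{L^2}.$$
The contraction principle gives a solution with $\|G\|_{L^2}\le3\kappa^{j+50}$, and the stated bounds follow.

Every operator above is built from transport, parabolic and elliptic equations and from uniformly convergent series. Each is strongly continuous in $B$, so the fixed point is continuous in $(B,F)$. ∎

## 5. Proof of the main result

### 5.1 Proof of Theorem 1.1

We choose $\eta_j$, $\nu_j$, $\Sigma_j$ and a set $K_j$ inductively. In the slow variables, $K_j$ consists of the pairs $(\beta',\beta'')$ supported in $\Sigma_j$ whose $C^{j+10}$ norms are at most $\eta_j$ and whose $C^k$ norms are at most $M_{j,k}$ for all $k$. This is a compact convex subset of $C^\infty$. Each pair defines a passive function
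$$b_j=\beta''\star(\beta'\star x_2)-x_2 .$$

At step $j$, first choose $\eta_j$ so small that two conditions hold:

- $\|b_j\|_{C^{j+3}}\le c_*2^{-C_*j}$;
- for every $i<j$, the $L^2$ norm of $\mathcal E(x_2+b_j)$, in the units of generation $i$, is at most $2^{-j}\kappa_i^{\,i+50}$.

Then choose $\nu_j\le1/j$ so small that Propositions 3.1 and 4.1 apply to all $B$ arising from $K_1\times\dots\times K_{j-1}$, and so that the pairs given by Proposition 4.1 have norm at most $\eta_j$. That proposition provides $\Sigma_j$ and the bounds $M_{j,k}$.

Given a point of $\prod_jK_j$, apply Proposition 4.1 for each $j$ with
$$B=\sum_{i<j}b_i,\qquad F=\sum_{i>j}\mathcal E(x_2+b_i).$$
This defines a continuous map from $\prod_jK_j$ to itself. By the Schauder–Tychonoff theorem it has a fixed point.

At the fixed point, $\Psi_\infty=x_2+\sum_ib_i$ is smooth. The $b_i$ have disjoint supports, so the right-hand side of (4.1) equals $\mathcal E(\Psi_\infty)$ for every $j$.

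Let $v_\infty=\nabla^\perp\Psi_\infty$, and let $g$ be the Leray projection of $\partial_tv_\infty+v_\infty\cdot\nabla v_\infty$. This force is smooth, time-periodic and of mean zero. For every $j$, (4.1) provides a time-periodic planar Navier–Stokes flow $v_j$ with viscosity $\nu_j$, force $g$ and mean $e_1$. It is smooth by parabolic regularity, and $\|v_j\|_\infty\le C$.

Let $\theta_j$ be given by Proposition 3.1. Then
$$u_j(t,x)=(v_j-e_1,\theta_j)(t,x_1+t,x_2),\qquad f(t,x)=(g,h)(t,x_1+t,x_2)$$
have all the stated properties. ∎

### 5.2 Conclusions

Theorem 1.1 shows that the bound $\varepsilon\lesssim U^3/\ell_0$ is attained by a single smooth force. No estimate $\varepsilon=o(U^3/\ell_0)$ can therefore hold for all solutions with smooth time-periodic forcing.

The theorem concerns particular solutions and a sequence of viscosities. We do not claim that these solutions are stable or typical. The force depends on time and is not band-limited. The corresponding question for a stationary band-limited force, as in [11, 13], remains open.

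## 6. Proof of the technical lemmas

**Proof of Lemma 2.1.** Let $\Upsilon$ be the radial decreasing solution of $-\Delta\Upsilon=\Upsilon_+^2$ in $\mathbb R^2$ with $\int\Upsilon_+^2=1$. It is positive exactly on a disc of some radius $r_0$. On the disc of radius $2r_0$, consider the system
$$\Omega=F(W),\quad W=-\tfrac1{2\pi}\log|\cdot|*\Omega+H+c+\lambda\cdot x,\qquad\int\Omega=1,\quad\int x\,\Omega=0 ,$$
for a continuous function $\Omega$, a number $c$ and a vector $\lambda$. For $F(t)=t_+^2$ and $H=0$, it has the solution $W=\Upsilon$.

The linearization there is Fredholm of index zero. An element of its kernel gives a solution of $-\Delta\dot W=2\Upsilon_+\dot W$, which we expand in angular modes.

- The modes of order at least two decay at infinity. They vanish by comparison with the positive mode-one solution $-\Upsilon'$.
- The first mode is a combination of the $\partial_i\Upsilon$, and is excluded by $\int x\,\dot\Omega=0$.
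- The radial mode is a multiple of $x\cdot\nabla\Upsilon+2\Upsilon$. This function grows logarithmically, so it is excluded by $\int\dot\Omega=0$.

The linearization is thus invertible. Fix a smooth $F\ge0$ that vanishes on $(-\infty,0]$ and is $C^1$-close to $t_+^2$ on a large interval. For small harmonic $H$, the implicit function theorem gives a solution, Lipschitz in $H$. By elliptic regularity, $\Omega$ is smooth and compactly supported, and $W$ is $C^2$-close to $\Upsilon$.

Set $\omega_\alpha=4\pi\gamma_\alpha\rho^{-2}\Omega_\alpha((y-z_\alpha)/\rho)$. In the rescaled variable, $\psi/4\pi\gamma_\alpha$ is the logarithmic potential of $\Omega_\alpha$, plus a constant, plus a harmonic function $H_\alpha$ with $H_\alpha(0)=0$.

The function $H_\alpha$ is $O(\rho)$, and it depends on the profiles with Lipschitz constant $O(\rho)$. These bounds are uniform in the number of clusters, because the velocity induced by a neutral cluster decays exponentially. The contraction principle therefore solves all the systems together.

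Since $\int F(W)\nabla W=0$, the force $\mathcal F_\alpha$ vanishes exactly when $\lambda_\alpha=0$. If all the forces vanish, $\omega$ is locally a function of $\psi$, so the flow is steady. The self-induced logarithmic force cancels by antisymmetry, which gives $\mathcal F_\alpha=f_\alpha+O(\rho)$.

Point 2 follows from the $C^2$-closeness to $\Upsilon$ in the core, and from the scale-invariant $C^2$-closeness to the logarithm between the core and radius $2r_1$. ∎

**Proof of Lemma 2.4.** Let $T$ be the delay of a cut-off row. By (2.1), $T$ has finitely many singular labels, near which $1\le|T''|\le C\operatorname{dist}^{-2}$.

Elsewhere the uncut delay is analytic and not affine, so at each point some derivative of order at least two is nonzero. This property survives the cutoff. The standard sublevel estimate then gives $|\{|T'-b|\le\eta\}|\le C\eta^c$, uniformly in $b$ and $L$.

We claim that for some $\alpha\in(0,1)$, all $r\ge1$, all $n_0\in\mathbb Z$ and all $\Lambda\ne0$,
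$$\sum_{|n-n_0|\le r}\big|\widehat{e^{i\Lambda T}}(n)\big|^2\le C(r/|\Lambda|)^{2\alpha}.\tag{6.1}$$
Let $g(x)=e^{i(\Lambda T(x)-n_0x)}$. Let $\vartheta$ cut off the $\eta$-neighbourhood of the singular labels and the set $|T'-n_0/\Lambda|\le\eta$. Then $\|(1-\vartheta)g\|^2\le C\eta^c$.

Moreover $\vartheta g=(bg)'-b'g$, where $b=\vartheta/i(\Lambda T'-n_0)$ satisfies $|b|+|b'|\le C|\Lambda|^{-1}\eta^{-4}$. So the frequencies of $\vartheta g$ of size at most $r$ have norm at most $Cr|\Lambda|^{-1}\eta^{-4}$. The choice $\eta=(r/|\Lambda|)^{1/5}$ proves (6.1).

Give the groups independent uniform phases, and put $M=M_0/\xi_0$. Averaging over a phase removes the cross terms between distinct frequencies. Hence the expected squares of the matrix entries of $\mathsf U$ are the transition probabilities of a Markov chain on $\mathcal K$.

Write $p=k_0+k_2$ and $q=k_0-k_2$. A group of type $+$ fixes $p$ and sends $q$ to $q'=q-2n$ with probability $|\widehat{e^{ipMT}}(n)|^2$. A group of type $-$ exchanges the roles of $p$ and $q$. On $\mathcal K$ we always have $\max(|p|,|q|)\ge\xi_0$.

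Let $W(p)=|p|^{-\alpha}$ for $|p|\ge\xi_0$, and $W(p)=2\xi_0^{-\alpha}$ otherwise.

- If $|p|\ge\xi_0$, then (6.1) gives $\mathbb EW(q')\le C\xi_0^{-\alpha}|Mp|^{-\alpha}$. This is at most $W(p)/2$ for large $M_0$.
- If $|p|<\xi_0$, then $|q'|\ge\xi_0$, so again $W(q')\le W(p)/2$.

Put $K=2\kappa^{-1/2}$. After $n$ groups, the probability that $|k|\le K$ is therefore at most $CK^\alpha\xi_0^{-\alpha}2^{-n}$. There are at most $CN^2K^2$ starting frequencies with $|k|\le K$.

For $n=C_0L$ with $C_0$ large, the expected squared Hilbert–Schmidt norm of $\Pi\mathsf U\Pi$ is at most $\frac14$. Some choice of phases achieves this bound. ∎
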